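\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eqdef}{\overset{\mbox{\tiny{def}}}{=}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\mom}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\numberwithin{equation}{section}

\begin{document}
\title[The Landau--Coulomb Equation near Vacuum]{Global Existence and Scattering near Vacuum for the Landau Equation with the Coulomb Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct unique global classical solutions to the spatially inhomogeneous Landau--Coulomb equation in the whole space for small initial data with nine derivatives. The data must be controlled by their own velocity marginal, which is true for an open and dense set of non-negative profiles in a weighted space. They need not be close to any Maxwellian. The solutions scatter pointwise at the rate $1/t$, and for each velocity the scattering state is a Maxwellian in the position variable. For this class of data, this answers the open question of whether finite regularity suffices near vacuum for the Coulomb potential.
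\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Collisions between the charged particles of a dilute plasma are described by the Landau equation
\begin{equation}\label{landau}
\partial_t F+v\cdot\nabla_x F=Q(F,F),\qquad F(0,x,v)=F_0(x,v).
\end{equation}
Here $F=F(t,x,v)\ge 0$ with $t\ge0$ and $x,v\in\R^3$. For the Coulomb potential the collision operator is
\begin{equation}\label{Qdef}
Q(f,h)=\nabla_v\cdot\big(A[f]\nabla_v h-B[f]h\big)=A[f]:\nabla_v^2h+fh,
\end{equation}
with the coefficients
$$
A[f](v)\eqdef\frac1{8\pi}\int_{\R^3}\frac{\Pi(v-v_*)}{|v-v_*|}f(v_*)\,dv_*,
\qquad
B[f](v)\eqdef-\frac1{4\pi}\int_{\R^3}\frac{v-v_*}{|v-v_*|^3}f(v_*)\,dv_*.
$$
The matrix $\Pi(\xi)$ is the orthogonal projection onto $\xi^\perp$. One has $B[f]=\nabla\cdot A[f]$ and $\nabla\cdot B[f]=-f$. Other potentials are modelled by replacing $|v-v_*|^{-1}$ with $|v-v_*|^{2+\gamma}$ in $A[f]$, so that the physical case is $\gamma=-3$.

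\subsection{A Brief History of the near Vacuum Problem}

Global solutions near vacuum were first obtained for the hard sphere Boltzmann equation by Illner and Shinbrot \cite{IS}. Bardos, Gamba, Golse and Levermore \cite{BGGL} built a scattering theory near small traveling Maxwellians for cut-off kernels with $-2<\gamma\le1$. For the Landau equation, Luk \cite{Luk} proved the stability of vacuum when $-2<\gamma<0$, and Chaturvedi \cite{Ch1} treated the hard potentials. For the Boltzmann equation without cut-off see \cite{Ch2,HL}.

All of these results need $\gamma>-2$. The collision frequency of a dispersing cloud is of size $t^{-3-\gamma}$, and only for $\gamma>-2$ is it integrable in time. In the Coulomb case it does not decay at all. Collisions then dominate eventually, however small the data are.

Two works from 2026 address this regime. Chaturvedi and Luk \cite{CL} studied the Landau--Coulomb equation linearized at a traveling Maxwellian. They showed that the microscopic part decays while the macroscopic part in general does not, and they observed that a proof of the stability of vacuum could not rest on transport alone. Li \cite{Li} studied the nonlinear equation near vacuum for the very soft and Coulomb potentials. That is the work closest to ours, and the picture of ``leafwise thermalization'' which appears below is taken up there before us. The question of whether finite regularity in $v$ suffices near vacuum for $\gamma\le-2$ is left open in \cite{Li}.

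Much more is known when collisions dominate from the start. Guo \cite{Guo} proved the stability of Maxwellians in a periodic box; see also \cite{SG,CM}. Guillen and Silvestre \cite{GS} proved that spatially homogeneous solutions of any size stay smooth, and Carrapatoso, Desvillettes and He \cite{CDH} gave their rate of relaxation. We rely on \cite{Guo,GS,CDH} below.

\subsection{Notation}

We write $\langle\xi\rangle=\sqrt{1+|\xi|^2}$ and $F^\sharp(t,y,v)\eqdef F(t,y+tv,v)$. For $t\ge1$ we use the variables
$$
z\eqdef x/t,\qquad y\eqdef x-tv,\qquad G(t,z,y)\eqdef F(t,x,v)=F^\sharp(t,y,z-y/t).
$$
At fixed $(t,x)$ the change from $v$ to $y$ multiplies $A$ by $t^{-2}$ and $\nabla^2$ by $t^2$. Hence \eqref{landau} becomes
\begin{equation}\label{Geq}
\partial_tG-t^{-2}y\cdot\nabla_zG=Q(G,G),
\end{equation}
where $Q$ now acts in $y$. It will do so everywhere except in the Appendix. We call a set $\{z=\text{constant}\}$ a \emph{ray}. Related rescalings are used in \cite{HL}.

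The \emph{collision invariants} are the linear combinations of $1,y_1,y_2,y_3,|y|^2$. The moments of a function $f(y)$ are
$$
\mom[f]\eqdef\int_{\R^3}(1,y,|y|^2)f(y)\,dy\in\R^5,
$$
and $f$ is \emph{microscopic} if $\mom[f]=0$. Derivatives of a microscopic function, in $y$ or in a parameter, are microscopic. We denote by $M_U$ the Maxwellian
$$
n(2\pi\theta)^{-3/2}e^{-|y-u|^2/(2\theta)},\qquad n,\theta>0,\quad u\in\R^3,
$$
whose moments equal $U$. The linearized operator at $f$ is
$$
L_fh\eqdef Q(f,h)+Q(h,f).
$$
It is classical that $L_fh$ is microscopic, that $Q(M_U,M_U)=0$, and that $L_{M_U}(\psi M_U)=0$ for every collision invariant $\psi$. Since $Q$ commutes with translations, it obeys the Leibniz rule in all variables.

For a weight $w(y)>0$ we put $\langle g,h\rangle_w=\int ghw\,dy$ and $|h|_w^2=\langle h,h\rangle_w$. The dissipation is measured by
$$
|h|_{D,w}^2\eqdef\int_{\R^3}\big(\sigma(\nabla h)+\jy^{-1}h^2\big)w\,dy,
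\qquad
\sigma(\xi)\eqdef\frac{|\xi|^2+|y\times\xi|^2}{\jy^3}.
$$
When $w=e^{b|y|^2}$ we write $\langle\cdot,\cdot\rangle_b$, $|\cdot|_b$ and $|\cdot|_{D,b}$. In particular $|\cdot|_0$ is the $L^2$ norm. Lastly $[f]\eqdef|\jy^4f|_0$, so that $[f]\le C_b\min\{|f|_b,|f|_{D,b}\}$ for $b>0$.

\section{Statement of the Main Results}

The velocity marginal of the initial datum is
$$
\lambda(v)\eqdef\int_{\R^3}F_0(x,v)\,dx.
$$
We assume that the datum is controlled by this marginal.

\subsection*{\bf Hypothesis on the initial data:}
{\it The function $F_0\in C^9(\R^6)$ is non-negative, $\lambda>0$, and for some $K\ge1$ we have
\begin{equation}\label{hyp}
|\partial_{x,v}^\alpha F_0(x,v)|\le K\lambda(v)e^{-|x|^2/K},\qquad|\alpha|\le9.
\end{equation}}

This hypothesis is unchanged when $F_0$ is multiplied by a positive constant, and $K$ may be as large as we please. Integration in $x$ gives
\begin{equation}\label{tempered}
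|\partial^\alpha\lambda|\le C\lambda\quad(|\alpha|\le9),\qquad\lambda(v)\le e^{C|v-v'|}\lambda(v').
\end{equation}
Here and below, $C$ and $c$ are positive constants which depend only on $K$ unless we say otherwise. The size of the datum is
$$
\eps\eqdef\sup_v\,\jv^4\lambda(v).
$$

The six vector fields $\Gamma=(\nabla_x,\,t\nabla_x+\nabla_v)$ commute with free transport; they act on $F^\sharp$ as $(\nabla_y,\nabla_v)$. We define
\begin{equation}\label{Fnorm}
\|F\|_{n,b}^2\eqdef\sup_{v_0\in\R^3}\sum_{|\alpha|\le n}\|\omega_{|\alpha|}\Gamma^\alpha F\|^2_{L^2_{x,v}},
\qquad
\omega_j\eqdef\frac{e^{b|y|^2/2}}{\jy^{j}\lambda(v)\langle v-v_0\rangle^2}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
For every $K\ge1$ there is an $\eps_0>0$ with the following property. If $F_0$ satisfies \eqref{hyp} and $\eps\le\eps_0$, then \eqref{landau} has a global non-negative classical solution $F$, with $\|F\|_{9,1/K}$ locally bounded in time. It is unique among non-negative solutions for which $\|F\|_{7,b}$ is locally bounded for some $b>0$. There is a function
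$$
F_\infty(x,v)=\frac{n(v)}{(2\pi\theta(v))^{3/2}}\exp\Big(-\frac{|x-u(v)|^2}{2\theta(v)}\Big),
$$
with $c\lambda\le n\le C\lambda$, $c\le\theta\le C$ and $|u|\le C$, such that for all $t\ge0$
\begin{equation}\label{scatter}
|F(t,x+tv,v)-F_\infty(x,v)|\le\frac{C\lambda(v)}{1+\lambda(v)t}\,e^{-c|x|^2}.
\end{equation}
Furthermore, given $\eta>0$, if $\eps$ is small in terms of $K$ and $\eta$ then
\begin{equation}\label{momclose}
\Big|\int_{\R^3}(1,x,|x|^2)(F_\infty-F_0)(x,v)\,dx\Big|\le\eta\,\lambda(v).
\end{equation}
\end{theorem}

In particular $F\le C\lambda(v)e^{-c|x-tv|^2}$, and the spatial density decays like $t^{-3}$. Even so, the solution does not stay near the free flow of its data. If $F_0=s\Phi$ and $s\to0$, then \eqref{momclose} shows that $s^{-1}F_\infty(\cdot,v)$ tends to the Maxwellian with the moments of $\Phi(\cdot,v)$. Thus the effect of the collisions is in general as large as the solution itself.

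The hypothesis is generic in the following sense. For $m\ge4$ let $Y_m$ be the space of $C^9$ functions with finite norm $\sum_{|\alpha|\le9}\sup\jv^me^{|x|^2}|\partial^\alpha\Phi|$, and let $Y_m^+$ be its cone of non-negative elements.

\begin{corollary}\label{generic}
There is a relatively open and dense set $\mathcal O\subset Y_m^+$ such that, for each $\Phi\in\mathcal O$, the conclusions of Theorem \ref{main} hold for $F_0=s\Phi$ and all small $s>0$. The threshold for $s$ is locally uniform in $\Phi$.
\end{corollary}

\begin{proof}
Let $\mathcal O$ be the set of $\Phi\in Y_m^+$ with $\inf_v\jv^m\int\Phi\,dx>0$. It is relatively open, and \eqref{hyp} holds on it with a locally uniform $K$. It is dense because $\Phi+\tau\jv^{-m}e^{-2|x|^2}\in\mathcal O$ for all $\Phi\in Y_m^+$ and $\tau>0$.
\end{proof}

We should say what is not proved. The threshold $\eps_0$ depends on $K$, so we do not obtain a full neighborhood of zero in $Y_m^+$. Compact support in $x$ is allowed, and so are polynomial and exponential tails in $v$. Faster decay in $v$ is excluded by \eqref{tempered}. We do not claim that our class contains the data considered in \cite{Li}.

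We now explain the proof. Along a ray, \eqref{Geq} is the homogeneous Landau equation run on the clock $r\approx\lambda(z)t$, forced by $t^{-2}y\cdot\nabla_zG$. After division by $\lambda(z)$ the data for this equation are large. The force is integrable in time as long as $\nabla_zG$ grows like a power of $t$ less than one. We can then follow a homogeneous solution until it is close to a Maxwellian and argue perturbatively afterwards. This is the strategy of Arkeryd, Esposito and Pulvirenti \cite{AEP}, combined with the decomposition around a local Maxwellian from \cite{LYY}. However it loses one derivative in $z$.

The whole difficulty at finite regularity is to recover this derivative. At top order the transport term must be integrated by parts, so we need an energy given by a pointwise weight. The collisions act for an infinite time, and the weight which makes them dissipative is $1/M$, where $M$ is the local Maxwellian. But a general solution does not lie in $L^2(1/M)$, and a lighter weight leaves an error which permits exponential growth. Lighter weights are usually handled by splitting the linearized operator \cite{Caf,GMM,CM}. Here the background varies from ray to ray and the top order derivatives do not decay.

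We recall the way Strain \cite{Strain} does without a spectral gap for the relativistic Boltzmann equation with soft potentials. Following \cite{Caf,SG}, momentum space is cut along a boundary which moves with time, and beyond that boundary time weights are exchanged for momentum weights. We use this exchange in Section \ref{secRay}, where it gives the decay of the microscopic part, much as in the $L^2$ theory of \cite{Strain}. At top order we build a moving boundary into the energy itself, through the weight
\begin{equation}\label{introW}
w=\frac{1}{\Lambda M+e^{-b|y|^2}},\qquad\Lambda\approx(1+r)^{5/4}.
\end{equation}
This is nearly a multiple of $1/M$ on a ball of radius comparable to $\sqrt{\log\Lambda}$, and it is a light Gaussian weight far outside. We prove that the collisions are dissipative for $w$ up to an error of size $1/\Lambda$, which is integrable in $r$. The price is that the top order norm may grow roughly like $\Lambda^{1/2}\approx r^{5/8}$, and the factor $t^{-2}$ in \eqref{Geq} can absorb this. A hierarchy in which the strongest norm is allowed to grow also appears in the linear analysis of \cite{CL}. We do not need the Duhamel expansion of \cite{Strain}.

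The paper is arranged as follows. Section \ref{secLin} contains the linear estimates for the weights \eqref{introW}. Section \ref{secHom} treats the homogeneous solutions. In Section \ref{secRay} we make a bootstrap assumption and deduce bounds and decay along the rays. We improve that assumption in Section \ref{secTop}, and we prove Theorem \ref{main} in Section \ref{secEnd}. The Appendix contains the local theory.

\section{Linear $L^2$ Bounds}\label{secLin}

In this section all functions depend on $y$ only. We state three lemmas, deduce from them the main estimate in Theorem \ref{almost}, and then prove the lemmas.

Fix $K_1\ge1$ and a compact set $\mathcal U\subset\R^5$ consisting of moments of Maxwellians. Let
$$
\mathcal F\eqdef\Big\{f\ge0:\ [f]\le K_1,\ \int f\,dy\ge1/K_1\Big\}.
$$
We consider the weights
\begin{equation}\label{weights}
w=\frac1\mu,\quad\mu=\Lambda M+e^{-b|y|^2},\quad M=M_U,\quad U\in\mathcal U,\quad\Lambda\ge0,\quad\frac{b_*}{400}\le b\le b_*.
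\end{equation}
Here $b_*>0$ is any number which is small enough in terms of $K_1$ and $\mathcal U$. In particular we require $b_*\theta\le1/4$ on $\mathcal U$, so that
\begin{equation}\label{wcomp}
M\le Ce^{-c|y|^2}e^{-b|y|^2},\qquad c(1+\Lambda)^{-1}e^{b|y|^2}\le w\le e^{b|y|^2}.
\end{equation}
The constants in this section depend on $K_1$, $\mathcal U$ and $b_*$. It is essential that they do not depend on $\Lambda$.

\begin{lemma}\label{tri}
For the weights \eqref{weights} we have
$$
|\langle Q(f,g),h\rangle_w|\le C[f]\,|g|_{D,w}|h|_{D,w}.
$$
\end{lemma}

\begin{lemma}\label{garding}
For $f\in\mathcal F$ and the weights \eqref{weights} we have
\begin{align}
\langle Q(f,h),h\rangle_w&\le-c|h|_{D,w}^2+C|h|_w^2,\label{G1}\\
\langle Q(f,h),h\rangle_b&\le-c|h|_{D,b}^2+C|h|_0^2.\label{G2}
\end{align}
\end{lemma}

\begin{lemma}\label{coercive}
There is a $\Lambda_0\ge1$ such that, for $\Lambda\ge\Lambda_0$ and microscopic $h$,
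$$
\langle L_Mh,h\rangle_w\le-c|h|_{D,w}^2.
$$
\end{lemma}

Next we drop the requirement that $h$ be microscopic.

\begin{theorem}\label{almost}
There is a $\delta>0$ with the following property. Suppose that $\Lambda\ge\Lambda_0$ and $[g]\le\delta$. Suppose also that $\Sigma$ is microscopic and $|\langle\Sigma,k\rangle_w|\le s|k|_{D,w}$ for all $k$. Then for every $h$
$$
\langle L_{M+g}h+\Sigma,h\rangle_w\le C\big(\Lambda^{-1}+\Lambda|g|_{D,b}^2\big)|h|_w^2+Cs^2.
$$
\end{theorem}

\begin{proof}
Project $h$ orthogonally in $L^2(w)$ onto the functions $\psi\mu$, where $\psi$ is a collision invariant. This gives $h=\psi\mu+k$. Since $\mu w=1$, the remainder $k$ is microscopic. Let $|\psi|$ be the Euclidean norm of the coefficients of $\psi$. From $\Lambda\int\psi^2M\le|\psi\mu|_w^2\le|h|_w^2$, from $|\nabla\mu|\le C\jy\mu$ and from \eqref{wcomp}, we obtain
$$
|\psi|\le C\Lambda^{-1/2}|h|_w,\qquad|\psi\mu|_{D,w}\le C|h|_w,\qquad[h]\le C\Lambda^{1/2}|h|_w.
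$$
The function $L_{M+g}h+\Sigma$ is microscopic, so it is orthogonal to $\psi\mu$. Also $L_M(\psi M)=0$. The quantity to be estimated therefore equals
$$
\langle L_Mk,k\rangle_w+\langle L_M(\psi e^{-b|y|^2}),k\rangle_w+\langle Q(g,h)+Q(h,g),k\rangle_w+\langle\Sigma,k\rangle_w.
$$
By Lemmas \ref{coercive} and \ref{tri}, and $w\le e^{b|y|^2}$, this is at most
$$
-c|k|_{D,w}^2+C\Big(|\psi|+[g]\big(|k|_{D,w}+|h|_w\big)+[h]\,|g|_{D,b}+s\Big)|k|_{D,w}.
$$
For small $\delta$ the term $C[g]|k|_{D,w}^2$ is absorbed. We finish with Young's inequality and $[g]\le C|g|_{D,b}$.
\end{proof}

To prove the lemmas we first record some standard bounds on the coefficients. We have
\begin{equation}\label{Aup}
\xi\cdot A[|f|]\xi=\frac1{8\pi}\int\frac{|(y-y_*)\times\xi|^2}{|y-y_*|^3}|f(y_*)|\,dy_*\le C[f]\,\sigma(\xi).
\end{equation}
Indeed, where $|y-y_*|\ge\jy/2$ the fraction is at most $C\langle y_*\rangle^2\sigma(\xi)$. Where $|y-y_*|\le\jy/2$ we have $\langle y_*\rangle\ge\jy/2$, and Cauchy--Schwarz bounds that part by $C\jy^{-7/2}[f]|\xi|^2$. The same splitting and the Hardy--Littlewood--Sobolev inequality give, for $j=0,1$,
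\begin{equation}\label{Bup}
\int\frac{\langle y_*\rangle^j|f(y_*)|}{|y-y_*|^2}\,dy_*\le C[f]\jy^{-2}+\jy^{j-4}\beta_f(y),\qquad\|\beta_f\|_{L^6}\le C[f].
\end{equation}

For $f\in\mathcal F$ there is a radius $\varrho=\varrho(K_1)$ such that $\{|y_*|\le\varrho\}$ carries mass at least $1/(2K_1)$. If $|\xi|=1$, then $|(y-y_*)\times\xi|$ is the distance from $y_*$ to the line $y+\R\xi$. By the $L^2$ bound, a thin tube around this line contains at most half of that mass. Moreover the distance is at least $|y\times\xi|/2$ when $|y\times\xi|\ge2\varrho$. Hence
\begin{equation}\label{Alow}
\xi\cdot A[f]\xi\ge c\,\sigma(\xi),\qquad\int\frac{f(y_*)}{|y-y_*|}\,dy_*\ge\frac c{\jy},\qquad f\in\mathcal F.
\end{equation}

Now we differentiate the weight. With $\zeta=(y-u)/\theta$ and $\chi=\Lambda M/\mu\in[0,1]$,
\begin{equation}\label{pdef}
p\eqdef\tfrac12\nabla\log w=\tfrac12\chi\zeta+(1-\chi)by,\qquad|p|\le C\jy,\qquad\sigma(p)\le C\jy^{-1}.
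\end{equation}
Put $\tilde h=h\sqrt w$. Then \eqref{pdef} implies, uniformly in $\Lambda$, that
\begin{equation}\label{Dequiv}
|h|_{D,w}^2\approx\int\big(\sigma(\nabla\tilde h)+\jy^{-1}\tilde h^2\big)dy,\qquad\|\jy^{-3/2}\tilde h\|_{H^1}\le C|h|_{D,w}.
\end{equation}
An integration by parts in \eqref{Qdef} gives
\begin{equation}\label{weak}
\langle Q(f,g),h\rangle_w=-\int\big(A[f](\nabla\tilde g-p\tilde g)-B[f]\tilde g\big)\cdot(\nabla\tilde h+p\tilde h)\,dy.
\end{equation}
When $g=h$ we use $\nabla\cdot B[f]=-f$ to write this as
\begin{equation}\label{identity}
\begin{gathered}
\langle Q(f,h),h\rangle_w=-\int\nabla\tilde h\cdot A[f]\nabla\tilde h\,dy+\int V\tilde h^2\,dy,\\
V\eqdef p\cdot A[f]p+B[f]\cdot p+\tfrac12f.
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma \ref{tri}]
The part of \eqref{weak} which contains $A[f]$ is controlled by Cauchy--Schwarz, \eqref{Aup}, \eqref{pdef} and \eqref{Dequiv}. For the other part, note that $\jy^{-3/2}(\nabla\tilde h+p\tilde h)$ has $L^2$ norm at most $C|h|_{D,w}$. By \eqref{Bup} and the Sobolev inequality,
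$$
\big|\jy^{3/2}B[f]\tilde g\big|_0\le C[f]\big(|\jy^{-1/2}\tilde g|_0+\|\jy^{-3/2}\tilde g\|_{L^3}\big)\le C[f]\,|g|_{D,w}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{garding}]
The function $\jy^3f+\beta_f$ is bounded in $L^2+L^6$. The Gagliardo--Nirenberg inequality and \eqref{Dequiv} thus give, for any $\tau>0$,
\begin{equation}\label{rough}
\int\big(f+\jy^{-3}\beta_f\big)\tilde h^2\,dy\le\tau|h|_{D,w}^2+C_\tau\int\jy^{-3}\tilde h^2\,dy.
\end{equation}
By \eqref{Aup}, \eqref{Bup} and \eqref{pdef} we have $V\le C(1+f+\jy^{-3}\beta_f)$. Then \eqref{G1} follows from \eqref{identity}, \eqref{Alow} and \eqref{rough}.

For \eqref{G2} we have $\Lambda=0$ and $p=by$. In the formula for $B[f]\cdot y$ write $y=(y-y_*)+y_*$. Then \eqref{Aup}, \eqref{Alow} and \eqref{Bup} with $j=1$ yield
$$
V\le-(cb-Cb^2)\jy^{-1}+C\big(\jy^{-2}+f+\jy^{-3}\beta_f\big),
$$
where $c$ and $C$ do not depend on $b\le1$. We take $b_*\le c/(2C)$ and use \eqref{rough}. This leaves the error $C\int\jy^{-2}\tilde h^2$. Outside a large ball it is absorbed by the dissipation, and inside it is at most $C|h|_0^2$.
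\end{proof}

\begin{proof}[Proof of Lemma \ref{coercive}]
We use the coercivity theorem of Degond--Lemou \cite{DL} and Guo \cite{Guo}. In our notation it states that if $h$ is microscopic and $|h|_{D,1/M}$ is finite, then
\begin{equation}\label{guo}
\langle L_Mh,h\rangle_{1/M}\le-c|h|_{D,1/M}^2.
\end{equation}

First we examine $V$ when $f=M$. Since $\Pi(y-y_*)(y-y_*)=0$ we have $B[M]=-A[M]\zeta$, and this vector is $O(\jy^{-2})$. From \eqref{pdef}, $p=\kappa\zeta+q$ with $b\theta\le\kappa\le\frac12$ and $|q|\le Cb$. Therefore
\begin{align*}
V&=-\kappa(1-\kappa)\,\zeta\cdot A[M]\zeta+(2\kappa-1)\,q\cdot A[M]\zeta+q\cdot A[M]q+\tfrac12M\\
&\le-(cb-Cb^2)\jy^{-1}+C\jy^{-2}.
\end{align*}
For small $b_*$ it follows that $-V\ge c\jy^{-1}$ outside a fixed ball, uniformly in $\Lambda$. Also $V$ is uniformly bounded.

Multiplying $w$ by a constant does not affect the claim, so we may take $\mu=M+\Lambda^{-1}e^{-b|y|^2}$. If the lemma fails, then there are $\Lambda_i\to\infty$, $U_i\to U$, $b_i\to b$ and microscopic functions $h_i$ such that $|h_i|_{D,w_i}=1$ and $\limsup q_i\le0$. Here
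\begin{multline*}
q_i\eqdef-\langle L_{M_i}h_i,h_i\rangle_{w_i}=\int\big(\nabla\tilde h_i\cdot A[M_i]\nabla\tilde h_i-V_i\tilde h_i^2\big)dy\\
-\int\big(\mu_i^{-1/2}\tilde h_i\,A[h_i]:\nabla^2M_i+M_i\tilde h_i^2\big)dy.
\end{multline*}
Along a subsequence $\tilde h_i\to\tilde h$, weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$. Put $h=\sqrt M\,\tilde h$. Since $M_i\le\mu_i\le Ce^{-b_i|y|^2}$, we have $[h_i-h]\to0$. Thus $h$ is microscopic, and the second integral in $q_i$ converges to the corresponding integral for $h$ and the weight $1/M$.

The potentials $V_i$ converge locally uniformly to the potential for the weight $1/M$, and $-V_i\ge0$ outside a fixed ball. So the first integral is lower semi-continuous, and
$$
-\langle L_Mh,h\rangle_{1/M}\le\liminf q_i\le0.
$$
By \eqref{guo} we get $h=0$. But then \eqref{Alow}, \eqref{Dequiv} and the bound on $V_i$ show that $q_i\ge c-o(1)$, which is a contradiction.
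\end{proof}

\section{Homogeneous Bounds and rapid Decay}\label{secHom}

Here we introduce the solutions which the gas follows along each ray. Fix $z_0\in\R^3$ and put
$$
\lambda_0\eqdef\lambda(z_0),\qquad\Omega_j\eqdef\{z:|z-z_0|<j\}.
$$
All estimates from now on are uniform in $z_0$. For $z\in\Omega_2$ let $\bar H=\bar H(r,y)$ solve
\begin{equation}\label{homog}
\partial_r\bar H=Q(\bar H,\bar H),\qquad\bar H(0,y)=F_0(y,z)/\lambda_0.
\end{equation}
Let $\bar U=\mom[\bar H(0)]$ and $\bar M=M_{\bar U}$. We suppress the dependence on $z$. We use the following two results on the homogeneous Landau--Coulomb equation.

\begin{itemize}
\item (Guillen and Silvestre \cite{GS}.) A non-negative datum which lies below a Maxwellian launches a global solution. It is bounded on bounded time intervals, it is smooth and rapidly decreasing for positive times, and its Fisher information $4\int|\nabla\sqrt{\bar H}|^2dy$ is non-increasing.
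\item (Carrapatoso, Desvillettes and He \cite[Theorem 2]{CDH}.) Suppose the datum has the moments of the standard Maxwellian, finite entropy, and finite moments of all orders. Then for each $j$ the relative entropy of the solution with respect to that Maxwellian is at most $C_j(1+r)^{-j}$. The constant depends only on $j$ and on bounds for the initial entropy and one initial moment.
\end{itemize}

\begin{proposition}\label{homprop}
There are $K_1$ and $\mathcal U$, depending only on $K$, such that the ball of radius $1/K_1$ around $\bar U$ lies in $\mathcal U$, and
$$
[\bar H(r)]\le K_1-1,\qquad[\bar M]\le K_1-1,\qquad\int\bar H(r)\,dy\ge2/K_1.
$$
Fix $b_*\le1/(2K)$ as in Section \ref{secLin} for this choice, and put $a\eqdef b_*/200$. Then
$$
|\bar H(r)-\bar M|_a\le\frac C{1+r},\qquad\int_0^r|\bar H|_{D,a}^2\,dr'\le C(1+r).
$$
\end{proposition}

\begin{proof}
By \eqref{hyp} and \eqref{tempered}, the mass of $\bar H(0)$ lies in $[c,C]$ and $|\partial^\alpha\bar H(0)|\le Ce^{-|y|^2/K}$. Hence its mean and temperature are bounded, and the $L^\infty$ bound keeps the temperature away from zero. This determines $\mathcal U$. The moments are conserved by \eqref{homog}.

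For a non-negative $C^2$ function $f$, Taylor's formula gives
$$
|\nabla f(y)|^2\le Cf(y)\sup_{|y'-y|\le1}\big(f(y')+|\nabla^2f(y')|\big).
$$
So the initial Fisher information is bounded, and the Sobolev inequality gives $\|\bar H(r)\|_{L^3}\le C$ for all $r$. In particular $|\cdot|^{-1}*\bar H\le C$. For even $\ell\ge2$ the symmetrized weak form of $Q$ then shows that
$$
\frac d{dr}\int\jy^\ell\bar H\,dy\le C_\ell\iint\frac{\jy^{\ell-2}\bar H(y)\bar H(y_*)}{|y-y_*|}\,dy_*dy\le C_\ell\int\jy^{\ell-2}\bar H\,dy.
$$
Thus all moments grow at most polynomially.

Let $d=\bar H-\bar M$. After a translation and a scaling, \cite{CDH} and the Csisz\'ar--Kullback inequality show that $\|d\|_{L^1}$ decays faster than any power of $r$. Since
$$
[d]^2\le\|d\|_{L^1}^{1/4}\,\|\jy^{32}d\|_{L^1}^{1/4}\,\|d\|_{L^3}^{3/2},
$$
we obtain $[d]\le C_j(1+r)^{-j}$ for every $j$. This determines $K_1$.

On a bounded time interval $\bar H$ and $y\cdot A[\bar H]y$ are bounded. So $Ce^{\kappa r}e^{-|y|^2/K}$ is a supersolution when $\kappa$ is large, and $\bar H$ keeps its Gaussian decay. We may therefore apply \eqref{G2} with $f=h=\bar H$ to get
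$$
|\bar H(r)|_{b_*}^2+\int_0^r|\bar H|_{D,b_*}^2\,dr'\le C(1+r).
$$
Finally $|d|_a^2\le|d|_0|d|_{b_*}$, which decays faster than any power.
\end{proof}

The numbers $K_1$, $b_*$, $a$, $\Lambda_0$ and $\delta$ are now fixed in terms of $K$.

\section{Nonlinear Bounds and Decay along the Rays}\label{secRay}

Our goal in this section is to show that slow growth of seven derivatives implies uniform bounds for six derivatives, together with decay of the microscopic part. We begin from the following local result, which is proved in the Appendix.

\begin{proposition}\label{local}
Assume \eqref{hyp} and $\eps\le1$. There are $T^*\in(0,\infty]$ and a non-negative solution of \eqref{landau} on $[0,T^*)$ with $\|F\|_{9,1/K}$ locally bounded. It is unique in the class described in Theorem \ref{main}. If $T^*<\infty$, then $\|F\|_{7,b}$ is unbounded on $[0,T^*)$ for every $b>0$.

Given $t_0\ge1$, if $\eps$ is small in terms of $K$ and $t_0$, then $T^*>t_0$ and for $t\le t_0$
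\begin{equation}\label{early}
\|F(t)\|_{9,1/K}\le C,\qquad|F^\sharp(t,y,v)-F_0(y,v)|\le t_0^{-1}\lambda(v)e^{-|y|^2/(3K)}.
\end{equation}
\end{proposition}

We will choose $t_0$ large in terms of $K$. We then take $\eps\le1/(2t_0)$ so small that \eqref{early} holds. No constant below depends on $t_0$. From now on $\partial^\alpha$ is a derivative in $(z,y)$. Define
$$
N_{n,b}(t)^2\eqdef\sup_{z_0}\frac1{\lambda_0^2}\sum_{|\alpha|\le n}\int_{\Omega_1}|\partial^\alpha G(t,z)|_b^2\,dz.
$$
By \eqref{tempered}, replacing $\Omega_1$ with $\Omega_2$ costs only a constant. For $t\ge1$ the map $(z,y)\mapsto(z-y/t,y)$ preserves volume and is uniformly bi-Lipschitz. It changes $\lambda$ and $\langle\cdot-v_0\rangle$ by factors of at most $Ce^{C|y|}$. Hence
\begin{equation}\label{equiv}
N_{n,b'}\le C_{b,b'}\|F\|_{n,b},\qquad\|F\|_{n,b'}\le C_{b,b'}N_{n,b},\qquad b'<b,\quad t\ge1.
\end{equation}
We use two slowly decreasing exponents, a familiar device in the Landau theory \cite{HST,Luk,CL}:
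$$
b_6(t)\eqdef100a(1+t^{-1/4}),\qquad b_7(t)\eqdef2a(1+t^{-1/4}).
$$
Both lie in the range allowed by \eqref{weights}. The bootstrap assumption, on an interval $[t_0,T]$ with $T<T^*$, is
\begin{equation}\label{boot}
\mathcal N(t)\eqdef N_{6,b_6(t)}(t)+N_{7,b_7(t)}(t)\le t^{3/4}.
\end{equation}
By \eqref{early} and \eqref{equiv} we have $\mathcal N(t_0)\le C$. The solution has two more derivatives, and a larger Gaussian exponent, than $\mathcal N$ measures. This makes $\mathcal N$ continuous in time, and it justifies the energy identities below.

Near $z_0$ we normalize the solution and the clock by
$$
H\eqdef G/\lambda_0,\qquad r\eqdef\lambda_0(t-t_0).
$$
Then \eqref{Geq} reads
\begin{equation}\label{Heq}
\partial_tH=\lambda_0Q(H,H)+R,\qquad R\eqdef t^{-2}y\cdot\nabla_zH.
\end{equation}
We decompose $H$ as
$$
U\eqdef\mom[H],\qquad M\eqdef M_U,\qquad g\eqdef H-M.
$$
The function $g$ is microscopic, and
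\begin{equation}\label{geq}
\partial_tU=\mom[R],\qquad\partial_tg=\lambda_0\mathcal Lg+S,
\end{equation}
where
$$
\mathcal Lh\eqdef Q(H,h)+Q(h,M),\qquad S\eqdef R-\partial_UM_U\cdot\mom[R].
$$
The input received by a ray is measured by
$$
J_n(z)\eqdef1+\sum_{|\alpha|\le n}\Big(|\partial^\alpha H(t_0,z)|_a+\int_{t_0}^T|\partial^\alpha R(t,z)|_a\,dt\Big).
$$
Since $b_7\ge2a$, assumption \eqref{boot} and the embedding $H^2(\Omega_2)\subset L^\infty(\Omega_2)$ give
\begin{equation}\label{Jbound}
\sup_{\Omega_2}|R|_a\le Ct^{-5/4},\qquad\sup_{\Omega_2}J_4\le C,\qquad\int_{\Omega_2}J_6^2\,dz\le C.
\end{equation}

\begin{theorem}\label{rays}
Assume \eqref{boot} with $t_0$ large. For almost every $z\in\Omega_2$, for $t\in[t_0,T]$ and for $|\alpha|\le6$ we have
\begin{gather}
|\partial^\alpha M|+|\nabla_y\partial^\alpha M|\le CJ_{|\alpha|}\jy^{14}M,\label{Mbound}\\
|\partial^\alpha g|_a^2+\lambda_0\int_{t_0}^T|\partial^\alpha g|_{D,a}^2\,dt\le CJ_{|\alpha|}^2.\label{gbound}
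\end{gather}
Furthermore
\begin{equation}\label{decay}
|\nabla_zU|\le C,\qquad|\partial_tU|\le Ct^{-2},\qquad|g|_0\le C(1+r)^{-7/4}.
\end{equation}
\end{theorem}

The first step is to bring every ray close to equilibrium. For $b\in\{a/2,a\}$ we use the time independent weight
$$
\bar w_b\eqdef\big(\Lambda_0\bar M+e^{-b|y|^2}\big)^{-1}\approx e^{b|y|^2}.
$$

\begin{lemma}\label{entry}
There is an $r_0=r_0(K)\ge1$ such that the following holds for $t_0$ large, $z\in\Omega_2$ and $t\in[t_0,T]$. We have $H\in\mathcal F$, $U\in\mathcal U$ and
\begin{equation}\label{zero}
|U-\bar U|\le Ct_0^{-1/4},\qquad|g|_a^2+\lambda_0\int_{t_0}^T|g|_{D,a}^2\,dt\le C.
\end{equation}
If $r\ge r_0$ then $[g]\le\delta$. Lastly, for microscopic $h$ and $b\in\{a/2,a\}$,
\begin{equation}\label{Lcoer}
\langle\mathcal Lh,h\rangle_{\bar w_b}\le-c|h|_{D,b}^2+C\,\mathbf 1_{r\le r_0}|h|_b^2.
\end{equation}
\end{lemma}

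\begin{proof}
Until $r_0$ is chosen, the constants in this proof are independent of it. Let $d=H-\bar H(r)$. By \eqref{early}, \eqref{hyp} and the mean value theorem in $v$, we have $|d(t_0)|_a\le C/t_0$. Together with \eqref{geq} and \eqref{Jbound} this gives the bound on $U-\bar U$. So $U\in\mathcal U$ for large $t_0$.

{\bf Step 1. The interval $r\le r_0$.} The difference solves
$$
\partial_td=\lambda_0\big(Q(\bar H,d)+Q(d,\bar H)+Q(d,d)\big)+R.
$$
As long as $|d|_a$ is below a small constant, Lemmas \ref{tri} and \ref{garding} imply
$$
\frac d{dt}|d|_a^2+c\lambda_0|d|_{D,a}^2\le C\lambda_0\big(1+|\bar H|_{D,a}^2\big)|d|_a^2+2|R|_a|d|_a.
$$
We apply Gronwall's inequality with Proposition \ref{homprop} and \eqref{Jbound}. If $t_0$ is large in terms of $r_0$, a continuity argument gives
\begin{equation}\label{dsmall}
|d|_a^2+\int_0^r|d|_{D,a}^2\,dr'\le e^{C(1+r_0)}t_0^{-1/2},\qquad r\le r_0.
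\end{equation}
On this interval we conclude that $H\in\mathcal F$ and that \eqref{zero} holds. Estimate \eqref{Lcoer} follows there from \eqref{G1} and Lemma \ref{tri}.

{\bf Step 2. The interval $r\ge r_0$.} We write
$$
\mathcal Lh=L_{\bar M}h+Q(H-\bar M,h)+Q(h,M-\bar M).
$$
For microscopic $h$, Lemmas \ref{coercive} and \ref{tri} give
$$
\langle\mathcal Lh,h\rangle_{\bar w_b}\le\big(-c+C|g|_a+C|U-\bar U|\big)|h|_{D,b}^2.
$$
Hence there is a $\delta_1=\delta_1(K)>0$ such that, for large $t_0$, the bound $|g|_a\le\delta_1$ implies \eqref{Lcoer}, $[g]\le\delta$ and $H\in\mathcal F$. While this bound holds, \eqref{geq} yields
$$
\frac d{dt}|g|_{\bar w_a}^2+c\lambda_0|g|_{D,a}^2\le Ct^{-5/4}|g|_{\bar w_a}.
$$
We integrate from $r=r_0$, where $g$ is controlled by \eqref{dsmall} and Proposition \ref{homprop}:
$$
|g|_a\le C(1+r_0)^{-1}+e^{C(1+r_0)}t_0^{-1/4}.
$$
Choose first $r_0$, and then $t_0$, so that this is at most $\delta_1/2$. By continuity the bound persists up to time $T$. The differential inequality then also bounds the dissipation in \eqref{zero}.
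\end{proof}

\begin{proof}[Proof of Theorem \ref{rays}]
{\bf Step 1. Uniform bounds.} By \eqref{geq} we have $|\partial_z^\alpha U|\le CJ_{|\alpha|}$. In a product of derivatives with total order at most six, at most one factor has order above three. All the other factors are bounded, by \eqref{Jbound}. The chain rule therefore gives \eqref{Mbound}, and also
$$
|\partial^\alpha g(t_0)|_a+\int_{t_0}^T|\partial^\alpha S|_a\,dt\le CJ_{|\alpha|}.
$$

We prove \eqref{gbound} by induction on $|\alpha|$, starting from \eqref{zero}. The function $h=\partial^\alpha g$ is microscopic and solves
$$
\partial_th=\lambda_0\mathcal Lh+\lambda_0\sum_{0<\beta\le\alpha}\binom\alpha\beta\Big(Q(\partial^\beta H,\partial^{\alpha-\beta}g)+Q(\partial^{\alpha-\beta}g,\partial^\beta M)\Big)+\partial^\alpha S.
$$
We have $[\partial^\beta H]\le CJ_{|\beta|}$ for $\beta<\alpha$ by induction, and $[\partial^\alpha H]\le C(J_{|\alpha|}+|h|_a)$. Thus \eqref{Lcoer}, Lemma \ref{tri} and Young's inequality give
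\begin{multline*}
\frac d{dt}|h|_{\bar w_a}^2+c\lambda_0|h|_{D,a}^2\le C\lambda_0\big(\mathbf 1_{r\le r_0}+|g|_{D,a}^2\big)|h|_a^2\\
+C\lambda_0\sum_{0<\beta\le\alpha}J_{|\beta|}^2|\partial^{\alpha-\beta}g|_{D,a}^2+C|\partial^\alpha S|_a|h|_a.
\end{multline*}
The coefficient of $|h|_a^2$ has a bounded time integral, by \eqref{zero}. The time integral of the sum is at most $C\sum J_{|\beta|}^2J_{|\alpha-\beta|}^2\le CJ_{|\alpha|}^2$, because one of the two indices is at most three. Gronwall's inequality proves \eqref{gbound}.

In particular
\begin{equation}\label{Hbound}
\sup_{\Omega_2}\sum_{|\alpha|\le4}|\partial^\alpha H|_a\le C,\qquad\sum_{|\alpha|\le6}\int_{\Omega_2}|\partial^\alpha H|_a^2\,dz\le C.
\end{equation}
This gives the bounds on $U$ in \eqref{decay}, and also $|S|_{a/2}\le Ct^{-2}$.

{\bf Step 2. Decay.} Let $E=|g|^2_{\bar w_{a/2}}$ and $r\ge r_0$. Since $\lambda_0^{-1}t^{-2}\le r^{-2}$, we deduce from \eqref{geq} and \eqref{Lcoer} that
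$$
\frac{dE}{dr}+c|g|_{D,a/2}^2\le Cr^{-2}E^{1/2}.
$$
As in \cite{SG,Strain}, we split into the sets $\{\jy\le r^{1/4}\}$ and $\{\jy>r^{1/4}\}$. On the first we use the dissipation. On the second we spend the extra weight in $|g|_a\le C$. This gives
$$
E\le r^{1/4}|g|_{D,a/2}^2+Ce^{-a\sqrt r/2}.
$$
With Young's inequality we arrive at $\frac{dE}{dr}+cr^{-1/4}E\le Cr^{-15/4}$. Hence $E\le Cr^{-7/2}$, which completes the proof of \eqref{decay}.
\end{proof}

\section{Top Order Bounds and slow Growth}\label{secTop}

We now recover the derivative and the weight that were lost in the previous section. The transport term will no longer be treated as a force.

\begin{theorem}\label{improve}
Assume \eqref{boot} with $t_0$ large. Then $\mathcal N(t)\le Ct^{2/3}$ on $[t_0,T]$.
\end{theorem}

We state three lemmas, prove the theorem, and then return to the lemmas. Let $\varphi(z)$ be a translate of a fixed smooth cut-off function, with $0\le\varphi\le1$, equal to one on $\Omega_1$ and supported in $\Omega_2$. For $|\alpha|\le7$ define
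$$
\mathcal E_\alpha(t)\eqdef\int\varphi^2|\partial^\alpha H|_w^2\,dz.
$$
The weight is $w=e^{b_6(t)|y|^2}$ when $|\alpha|\le6$. When $|\alpha|=7$ it is
\begin{equation}\label{topW}
w=\big(\Lambda(t)M(t,z,y)+e^{-b_7(t)|y|^2}\big)^{-1},\qquad\Lambda(t)\eqdef\Lambda_0(1+r)^{5/4}.
\end{equation}
In both cases $\mathcal E_\alpha(t_0)\le C$. The first lemma disposes of the transport.

\begin{lemma}\label{transport}
For $|\alpha|\le7$ we have
$$
\frac d{dt}\mathcal E_\alpha\le Ct^{-9/8}(1+\mathcal E_\alpha)+2\lambda_0\int\varphi^2\langle\partial^\alpha Q(H,H),\partial^\alpha H\rangle_w\,dz.
$$
\end{lemma}

The second controls the heavy weight below top order.

\begin{lemma}\label{heavy}
For $|\alpha|\le6$ we have
$$
\int_{\Omega_2}|\partial^\alpha H|_{b_6(t)}^2\,dz+\lambda_0\int_{t_0}^t\!\int_{\Omega_2}|\partial^\alpha H|_{D,b_6(t')}^2\,dz\,dt'\le C(1+r).
$$
\end{lemma}

The third carries our information about $g$ up to the exponent $4a\ge b_7$.

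\begin{lemma}\label{interp}
We have
\begin{gather}
\sup_{\Omega_2}|g|_{D,4a}\le C(1+r)^{-6/5},\label{I1}\\
\sum_{|\alpha|\le6}\lambda_0\int_{t_0}^t\!\int_{\Omega_2}|\partial^\alpha g|_{D,4a}^2\,dz\,dt'\le C(1+r)^{1/25}.\label{I2}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{improve}]
Since $r\le t$, Lemma \ref{heavy} handles all the terms with $|\alpha|\le6$. Let $|\alpha|=7$ and $h=\partial^\alpha H$. Then
$$
\partial^\alpha Q(H,H)=L_Hh+\Sigma,\qquad\Sigma=\sum_{0<\beta<\alpha}\binom\alpha\beta Q(\partial^\beta H,\partial^{\alpha-\beta}H).
$$
The function $\Sigma$ is microscopic, being the difference of two microscopic functions. By Lemma \ref{tri} we have $|\langle\Sigma,k\rangle_w|\le s|k|_{D,w}$, where
$$
s=C\sum_{0<\beta<\alpha}[\partial^\beta H]\,|\partial^{\alpha-\beta}H|_{D,w}.
$$
We claim that for $z\in\Omega_2$
\begin{equation}\label{claim}
\langle L_Hh+\Sigma,h\rangle_w\le C(1+r)^{-23/20}|h|_w^2+Cs^2.
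\end{equation}
For $r\ge r_0$ this follows from Theorem \ref{almost} and \eqref{I1}, since $\frac54-\frac{12}5=-\frac{23}{20}$. For $r\le r_0$ the quantities $\Lambda$ and $|H|_{D,w}$ are bounded, and $[h]\le C|h|_w$. The claim then follows from \eqref{G1}, Lemma \ref{tri} and Young's inequality.

Next we estimate $s$. We use $w\le1/(\Lambda M)$ with \eqref{Mbound} for the Maxwellian, and $w\le e^{4a|y|^2}$ for the remainder. For $|\alpha'|\le6$ this gives
$$
|\partial^{\alpha'}H|_{D,w}^2\le C\Lambda^{-1}J_{|\alpha'|}^2+C|\partial^{\alpha'}g|_{D,4a}^2.
$$
If $|\beta|\le4$ then $[\partial^\beta H]$ is bounded, by \eqref{Hbound}. If $5\le|\beta|\le6$ then it is bounded in $L^2(\Omega_2)$. In that case $|\alpha-\beta|\le2$, and we estimate the other factor in $L^\infty(\Omega_2)$ at the cost of two derivatives in $z$. With \eqref{Jbound} we obtain
$$
\int_{\Omega_2}s^2\,dz\le C\Lambda^{-1}+C\sum_{|\alpha'|\le6}\int_{\Omega_2}|\partial^{\alpha'}g|_{D,4a}^2\,dz.
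$$

Insert \eqref{claim} into Lemma \ref{transport}. The functions $t^{-9/8}$, $\lambda_0(1+r)^{-23/20}$ and $\lambda_0\Lambda^{-1}$ have bounded time integrals. Gronwall's inequality and \eqref{I2} therefore give $\mathcal E_\alpha\le C(1+r)^{1/25}$. By \eqref{wcomp},
$$
\int_{\Omega_1}|h|_{b_7(t)}^2\,dz\le C\Lambda\,\mathcal E_\alpha\le C(1+r)^{\frac54+\frac1{25}}\le Ct^{4/3}.
$$
Taking the supremum over $z_0$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{transport}]
Let $\mathcal T=\partial_t-t^{-2}y\cdot\nabla_z$. We first show that both weights satisfy
\begin{equation}\label{Tw}
\mathcal Tw\le\big(-ct^{-5/4}\jy^2+Ct^{-9/8}\big)w.
\end{equation}
This is clear for $e^{b_6(t)|y|^2}$. For \eqref{topW} put $\mu=1/w$. The function $\Lambda$ increases, and $|\mathcal TM|\le Ct^{-2}\jy^3M$ by \eqref{decay}. Hence
\begin{align*}
\mathcal T\mu&\ge\tfrac a2t^{-5/4}|y|^2(\mu-\Lambda M)-Ct^{-2}\jy^3\Lambda M\\
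&\ge\tfrac a2t^{-5/4}|y|^2\mu-Ct^{-5/4}\jy^3\Lambda M.
\end{align*}
By \eqref{wcomp} we have $\Lambda M/\mu\le\min\{1,C\Lambda e^{-c|y|^2}\}$. Thus
$$
\jy^3\Lambda M/\mu\le C(1+\log\Lambda)^{3/2}\le Ct^{1/8},
$$
and \eqref{Tw} follows.

Let $h=\partial^\alpha H$. Then $\mathcal Th=\lambda_0\partial^\alpha Q(H,H)+t^{-2}k$, where $k$ is a linear combination of derivatives of $H$ of order $|\alpha|$. By \eqref{boot} and \eqref{wcomp},
$$
\int_{\Omega_2}\big(|h|_w^2+|k|_w^2\big)dz\le Ct^{3/2}.
$$
Now expand $\frac d{dt}\mathcal E_\alpha=\iint\mathcal T(\varphi^2h^2w)\,dy\,dz$. The term containing $k$ is at most $Ct^{-5/4}\mathcal E_\alpha^{1/2}$. When $\mathcal T$ falls on $\varphi^2$ we obtain at most
$$
2t^{-2}\iint\varphi|\nabla\varphi||y|h^2w\le ct^{-5/4}\iint\varphi^2\jy^2h^2w+Ct^{-11/4}t^{3/2},
$$
with the constant $c$ of \eqref{Tw}. The first term on the right is cancelled by \eqref{Tw}, and the second equals $Ct^{-5/4}$.
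\end{proof}

\begin{proof}[Proof of Lemma \ref{heavy}]
We use induction on $|\alpha|$, for all $z_0$ at once. It suffices to prove the estimate on $\Omega_1$. Indeed $\Omega_2$ is covered by a fixed number of unit balls, and by \eqref{tempered} these have comparable values of $\lambda_0$ and $r$.

Let $h=\partial^\alpha H$. Since $H\in\mathcal F$, estimate \eqref{G2} and Lemma \ref{tri} give
$$
\langle\partial^\alpha Q(H,H),h\rangle_{b_6}\le-c|h|_{D,b_6}^2+C|h|_0^2+C\sum_{0<\beta\le\alpha}[\partial^\beta H]^2|\partial^{\alpha-\beta}H|_{D,b_6}^2.
$$
We integrate over $\Omega_2$ and use \eqref{Hbound}. The term $|h|_0^2$ contributes a constant. For $|\beta|\le4$ the factor $[\partial^\beta H]$ is bounded. For $|\beta|\ge5$ it is bounded in $L^2(\Omega_2)$, and we apply the Sobolev embedding in $z$ to the other factor. In both cases the sum contributes at most
$$
C\sum_{|\alpha'|<|\alpha|}\int_{\Omega_2}|\partial^{\alpha'}H|_{D,b_6}^2\,dz.
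$$
After multiplication by $\lambda_0$ and integration in time, all these contributions are at most $C(1+r)$ by the induction hypothesis. Lemma \ref{transport} and Gronwall's inequality complete the step.
\end{proof}

\begin{proof}[Proof of Lemma \ref{interp}]
Recall that $b_6\ge100a$. By \eqref{Mbound} and \eqref{Jbound}, Lemma \ref{heavy} remains true with $g$ in place of $H$. H\"older's inequality gives
\begin{equation}\label{holder}
|h|_{D,4a}\le|h|_{D,0}^{24/25}|h|_{D,100a}^{1/25}.
\end{equation}
Estimate \eqref{I2} now follows from \eqref{gbound}, Lemma \ref{heavy} and H\"older's inequality in $(t,z)$.

By \eqref{gbound} the function $g$ is bounded in $H^4_y$, uniformly on $\Omega_2$. Interpolating with \eqref{decay}, we get $|g|_{D,0}\le C\|g\|_{H^1_y}\le C(1+r)^{-21/16}$. Lemma \ref{heavy} and the Sobolev embedding in $z$ give $|g|_{D,100a}\le C(1+r)^{1/2}$. Since $\frac{24}{25}\cdot\frac{21}{16}-\frac1{50}>\frac65$, estimate \eqref{I1} follows from \eqref{holder}.
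\end{proof}

\section{Global Existence and Scattering}\label{secEnd}

We can now assemble the proof of the main result.

\begin{proof}[Proof of Theorem \ref{main}]
{\bf Step 1. Existence and uniqueness.} We have $\mathcal N(t_0)\le C$, and under \eqref{boot} Theorem \ref{improve} gives $\mathcal N(t)\le Ct^{2/3}$. Neither constant depends on $t_0$ or $T$. For large $t_0$, assumption \eqref{boot} therefore holds strictly at $t_0$ and improves to $\mathcal N(t)\le\frac12t^{3/4}$. By continuity it holds on all of $[t_0,T^*)$. If $T^*$ were finite, then $\|F\|_{7,a}$ would be bounded on $[0,T^*)$ by \eqref{equiv}. Proposition \ref{local} thus gives $T^*=\infty$, and it also gives uniqueness. The estimates of Sections \ref{secRay} and \ref{secTop} now hold for all $t\ge t_0$.

{\bf Step 2. Scattering.} Fix $v$ and take $z=z_0=v$. By \eqref{decay} there is a $U_\infty\in\mathcal U$ with $|U-U_\infty|\le C/t$. Define
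$$
F_\infty(y,v)\eqdef\lambda(v)M_{U_\infty}(y).
$$
The bounds on $n$, $u$ and $\theta$ follow from the compactness of $\mathcal U$. Moreover $|M-M_{U_\infty}|\le Ct^{-1}e^{-c|y|^2}$.

From \eqref{Hbound} and the Sobolev embedding in $y$ we have
\begin{equation}\label{point}
|g|\le Ce^{-a|y|^2/4},\qquad|\nabla_zG(t,z',y)|\le C\lambda(z')e^{-a|y|^2/4}\quad\text{for all }z'\in\R^3.
\end{equation}
Also, by \eqref{decay},
$$
\|g\|_{L^\infty_y}\le C|g|_0^{5/8}\|g\|_{H^4_y}^{3/8}\le C(1+r)^{-35/32}.
$$
Combining the two bounds on $g$, we get $|g|\le C(1+r)^{-1}e^{-c|y|^2}$.

Finally $F^\sharp(t,y,v)=G(t,v+y/t,y)$. By \eqref{point} and \eqref{tempered} this differs from $G(t,v,y)$ by at most $Ct^{-1}\lambda(v)e^{-c|y|^2}$. For $t\ge t_0$ we have shown that
$$
|F^\sharp(t,y,v)-F_\infty(y,v)|\le C\lambda(v)\Big(\frac1{1+r}+\frac1t\Big)e^{-c|y|^2}.
$$
Since $\lambda(v)t_0\le\frac12$, both fractions are at most $2/(1+\lambda(v)t)$. This is \eqref{scatter}. For $t\le t_0$ we have $\lambda(v)t\le\frac12$, and \eqref{scatter} follows from \eqref{hyp} and \eqref{early}.

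{\bf Step 3. The moments of the limit.} By \eqref{zero} we have $|U_\infty-\bar U|\le Ct_0^{-1/4}$. We may take $t_0$ as large as we wish, at the cost of making $\eps$ smaller. This proves \eqref{momclose}.
\end{proof}

\section*{Appendix: The Local Theory}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

Here we prove Proposition \ref{local}. The method is the energy argument of \cite{HST,Luk}, which uses no lower bound on the diffusion. We must check that it works with the weights \eqref{Fnorm} and loses nothing in the Gaussian exponent. In this appendix $Q$ acts in $v$, and $0\le t\le T$. Constants may depend on $T$ and on the exponents $b,b'>0$.

Let $E\ge0$ be given, and consider the linear equation
\begin{equation}\label{linear}
\partial_tF+v\cdot\nabla_xF=Q(E,F)=A[E]:\nabla_v^2F+EF.
\end{equation}
We claim that for $7\le n\le9$ and $|\alpha|\le n$, uniformly in $v_0$,
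\begin{equation}\label{tame}
\frac d{dt}\|\omega_{|\alpha|}\Gamma^\alpha F\|_{L^2}^2\le C\eps\big(\|E\|_{7,b'}\|F\|_{n,b}+\|E\|_{n,b'}\|F\|_{n-1,b}\big)\|F\|_{n,b}.
\end{equation}

Put $y_*=x-tv_*$. Then $|y|\le|y_*|+t|v-v_*|$ and $\Pi(v-v_*)y=\Pi(v-v_*)y_*$. So for any function $f$,
$$
\jy|A[f]|+|y\cdot A[f]y|\le CP[f](x),\qquad P[f](x)\eqdef\|\jv^2\jy^2f(x,\cdot)\|_{L^2_v}.
$$
Derivatives pass through $A$, and in particular $\jy|B[f]|\le CP[\nabla_vf]$. We sum over unit cubes in $v$ using $\lambda\le\eps\jv^{-4}$, and apply the Sobolev embedding. This gives
\begin{gather*}
\|P[\Gamma^\beta E]\|_{L^2_x}\le C\eps\|E\|_{|\beta|,b'},\qquad\|P[\Gamma^\beta E]\|_{L^\infty_x}\le C\eps\|E\|_{|\beta|+2,b'},\\
\|\Gamma^\beta E\|_{L^\infty}\le C\eps\|E\|_{|\beta|+4,b'}.
\end{gather*}
By \eqref{tempered}, each derivative of $\omega_j$ costs at most one power of $\jy$. Hence
\begin{equation}\label{wsob}
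\|\omega_{|\beta|+2}\Gamma^\beta F\|_{L^\infty_xL^2_v}\le C\|F\|_{|\beta|+2,b},\qquad\|\omega_{|\beta|+4}\Gamma^\beta F\|_{L^\infty}\le C\|F\|_{|\beta|+4,b}.
\end{equation}

The weight $\omega=\omega_{|\alpha|}$ is constant along free transport. To prove \eqref{tame} we must therefore estimate
$$
\iint Q(\Gamma^\beta E,\Gamma^{\alpha-\beta}F)\,\Gamma^\alpha F\,\omega^2\,dx\,dv,\qquad0\le\beta\le\alpha.
$$

{\bf Case 1: $\beta=0$.} We use the identity \eqref{identity} in the variable $v$, with $p=\nabla_v\log\omega=-bty+O(1)$. Its first term is non-positive, and the bounds above give $V\le C\eps\|E\|_{4,b'}$.

{\bf Case 2: the second order term with $|\beta|=1$.} Let $f=\Gamma^{\alpha-\beta}F$ and $\mathsf A=\omega^2A[\Gamma^\beta E]$. Two integrations by parts give
$$
\iint(\mathsf A:\nabla_v^2f)\,\Gamma^\beta f=\frac12\iint\nabla_vf\cdot(\Gamma^\beta\mathsf A)\nabla_vf-\iint(\nabla_v\cdot\mathsf A)\cdot\nabla_vf\;\Gamma^\beta f.
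$$
The factor $\jy$ which comes from differentiating $\omega$ is cancelled by the decay of $A$. So the first derivatives of $\mathsf A$ are at most $C\eps\|E\|_{4,b'}\omega^2$, which suffices.

{\bf Case 3: the second order term with $|\beta|\ge2$.} For $|\beta|\le5$ we bound $A[\Gamma^\beta E]$ in $L^\infty$ by $C\eps\|E\|_{7,b'}$. For $|\beta|\ge6$ we bound it in $L^2_xL^\infty_v$ and use the first estimate in \eqref{wsob}.

{\bf Case 4: the term $\Gamma^\beta E\,\Gamma^{\alpha-\beta}F$ with $\beta\ne0$.} For $|\beta|\le3$ we bound the first factor in $L^\infty$. For $|\beta|\ge4$ we bound it in $L^2$ and use the second estimate in \eqref{wsob}. This completes the proof of \eqref{tame}.

To solve \eqref{linear}, add the viscosity $\tau\Delta_{y,v}$ to the equation for $F^\sharp$. In the energy estimate this produces a factor $C\tau\jy^2$, which is absorbed by replacing $b$ with $b-C\tau t$. The maximum principle gives $F\ge0$, and we let $\tau\to0$.

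We then iterate. Let $F^0$ be the free flow of $F_0$, and let $F^{i+1}$ solve \eqref{linear} with $E=F^i$ and datum $F_0$. By \eqref{hyp}, the norm $\|F_0\|_{9,1/K}$ is bounded in terms of $K$. We integrate \eqref{tame} in time and take the supremum in $v_0$. This bounds $\|F^i\|_{9,1/K}$ uniformly in $i$ on a short interval.

The difference $d^i=F^{i+1}-F^i$ solves \eqref{linear} with $E=F^i$ and the extra source $Q(d^{i-1},F^i)$. Case 1 and \eqref{wsob} give
$$
\|d^i(t)\|_{0,b/2}^2\le C\int_0^t\|F^i\|_{7,b}\big(\|d^i\|_{0,b/2}^2+\|d^{i-1}\|_{0,b/2}^2\big)dt'.
$$
Hence the iteration converges to a non-negative solution, which is classical by the Sobolev embedding. The same estimate, applied to the difference of two solutions, proves uniqueness. The construction can be restarted as long as $\|F\|_{9,1/K}$ stays bounded.

Suppose that $\|F\|_{7,b'}$ is bounded on a finite interval $[0,T^*)$. Then \eqref{tame} with $E=F$ and $n=7$ is linear in $\|F\|_{7,1/K}^2$, so that norm is bounded too. With $b'=b=1/K$ the same argument applies to $n=8$ and then to $n=9$. The solution therefore extends beyond $T^*$.

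Finally take $T=t_0$, and take $\eps$ so small that $C\eps t_0\ll1$. Then \eqref{tame} keeps $\|F\|_{9,1/K}$ below twice its initial value on $[0,t_0]$. This is the first estimate in \eqref{early}, with a constant independent of $t_0$. By \eqref{wsob} and the bounds on the coefficients,
$$
|\partial_tF^\sharp|=|Q(F,F)^\sharp|\le C\eps\lambda(v)e^{-|y|^2/(3K)}.
$$
The second estimate in \eqref{early} follows when $C\eps t_0^2\le1$. \qed

\end{document}
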